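\documentclass[11pt]{amsart}
\usepackage{a4wide,amssymb}

\newcommand{\w}{\omega}
\newcommand{\e}{\varepsilon}
\newcommand{\cf}{\mathrm{cf}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\cc}{{}^\frown}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\title{A J\'onsson semigroup which is not a group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
In 1971 McKenzie proved that under GCH every J\'onsson semigroup is a group. We show that his conclusion is independent of ZFC, modulo large cardinals: (i) relative to infinitely many supercompact cardinals, it is consistent that there is a J\'onsson semigroup without idempotents; (ii) if no inner model has a measurable cardinal, then every J\'onsson semigroup is a group, whatever the values of the continuum function are.
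\end{abstract}
\maketitle

\section{Introduction}

An infinite semigroup $S$ is said to be
\begin{itemize}
\item {\em J\'onsson} if all its proper subsemigroups have cardinality less than $|S|$;
\item {\em Shelah} if there is $n$ such that $X^n=S$ whenever $X\subseteq S$ and $|X|=|S|$.
\end{itemize}
The Pr\"ufer groups are countable J\'onsson semigroups. Uncountable examples go back to Shelah \cite{Shelah}, who obtained a Shelah group of size $\lambda^+$ from $2^\lambda=\lambda^+$. Banakh \cite{Banakh} lowered the exponent $n$ in this theorem to $36$, and Po\'or and Rinot \cite{PR} constructed Shelah groups in ZFC.

All these semigroups are groups. McKenzie \cite{McK} proved that this is unavoidable under the Generalized Continuum Hypothesis: GCH implies that every J\'onsson semigroup is a group (see also \cite{Coleman}, \cite{DK}). Thus under GCH J\'onsson's problem for semigroups reduces to a problem about groups. As far as we know, it has remained open whether this reduction can be proved in ZFC. Our main result says that it cannot.

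\begin{theorem}\label{t:main} If ZFC is consistent with the existence of infinitely many supercompact cardinals, then it is consistent with the existence of a J\'onsson semigroup without idempotents.
\end{theorem}

Some large cardinal assumption is necessary, by the following ZFC strengthening of McKenzie's theorem. Here $\cf([\mu]^\w)$ is the cofinality of the family of countable subsets of $\mu$ under inclusion.

\begin{theorem}\label{t:zfc} Suppose that a J\'onsson semigroup of cardinality $\kappa$ is not a group. Then $\cf(\kappa)=\w$, and $\kappa$ is a limit of singular cardinals $\mu$ with $\cf([\mu]^\w)\ge\kappa$. In particular, $\kappa\ge\aleph_{\w^2}$ and there is an inner model with a measurable cardinal.
\end{theorem}

Theorem~\ref{t:zfc} is proved in Section~\ref{s:zfc}. The proof of Theorem~\ref{t:main} has a set-theoretic half and a geometric half. In Section~\ref{s:force} we force a combinatorial principle $(\star)$, and in Section~\ref{s:labels} we convert it into a sequence of monoids $G_n$ linked by homomorphisms. The kind of cardinal arithmetic demanded by Theorem~\ref{t:zfc} was first shown consistent by Gitik and Magidor \cite{GM}; we use a different Prikry-type forcing.

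In Sections~\ref{s:step} and \ref{s:tower} we construct, in ZFC, a countable semigroup whose generators are arranged in levels, and which is generated by any set containing arbitrarily ``small'' elements. As in Ol'shanskii's monsters \cite{Ol}, generation is enforced by small cancellation relations. The device of rescaling the metric after each step, so that the constants stay uniform, is due to Delzant and Gromov \cite{DG}; see also \cite{Coulon}. What has to be added is control of positive words. In Section~\ref{s:main} we label generators of level $n$ by elements of $G_n$ and obtain the required semigroup. Section~\ref{s:final} contains some questions.

\section{Preliminaries}

We write $S^1$ for the semigroup $S$ with a new identity $1$ adjoined. ``Almost all'' means all but finitely many.

We use freely the basic geometry of $\delta$-hyperbolic graphs \cite{BH}: approximation of polygons by trees, and stability of quasi-geodesics and local geodesics. In a torsion-free hyperbolic group the centralizer of a nontrivial element is cyclic and malnormal.

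For an element $r$ of a group with a $\delta$-hyperbolic Cayley graph, let $\|r\|$ be the least length of a geodesic $[x,rx]$. The translates of such a geodesic by the powers of $r$ form the {\em axis} of $r$. If $\|r\|\gg\delta$, the axis is $O(\delta)$-close to a geodesic. The {\em advance} of a path along an axis, or along any oriented path close to a geodesic, is the signed distance between the projections of its ends. It is additive under concatenation. Its absolute value is called the {\em overlap}. A geodesic with overlap $a$ runs $O(\delta)$-close to the axis for a length $a-O(\delta)$.

We need the following form of Greendlinger's lemma over hyperbolic groups; see \cite{Delzant}, \cite{Ol93}, and also \cite{Coulon}.

\begin{lemma}\label{l:SC} For all $\delta,\nu>0$ there is $C_0$ with the following property. Let $F$ be a torsion-free group with a locally finite $\delta$-hyperbolic Cayley graph, and let $\theta\ge1$. Let $R=R^{-1}$ be a finite union of conjugacy classes of elements which are not proper powers and satisfy $\|r\|\ge C_0\theta$. Suppose that the axes of $r,r'\in R$ overlap by at most $\theta$ unless $r'=r^{\pm1}$. Then $F/\langle R\rangle$ is torsion-free, and for $g\in\langle R\rangle\setminus\{1\}$ every path from a vertex $x$ to $gx$ advances by at least $(1-\nu)\|r\|$ along the axis of some $r\in R$.
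\end{lemma}

\section{Restrictions in ZFC}\label{s:zfc}

In this section we prove Theorem~\ref{t:zfc}. Claims~\ref{c:sing} and \ref{c:cf} are essentially due to McKenzie, and Claim~\ref{c:unb} is a variant of a result of Kearnes and Oman \cite{KO}. We include their short proofs.

Let $S$ be a J\'onsson semigroup of size $\kappa$ which is not a group. Call a set {\em small} if it has size less than $\kappa$. Clearly $S=SS$. Proper one-sided ideals are small, so
\begin{equation}\label{e:div}
\{z:y\notin zS^1\}\mbox{ and }\{z:y\notin S^1z\}\mbox{ are small for every }y\in S.
\end{equation}
The set $\{z:zS=S\}$ and its complement are closed under products, so one of them is $S$. The same is true on the other side. As $S$ is not a group, we may assume that all the sets $zS$ are small.

\begin{claim}\label{c:sing} The cardinal $\kappa$ is singular.
\end{claim}

\begin{proof} Suppose that $\kappa$ is regular. Given $y=y'y''\in S$, let $\Omega=y'S^1$. By \eqref{e:div}, $\Omega\subseteq S^1z$ for some $z$, so the right action of $x\in S$ on $\Omega$ depends only on $zx$. Hence $\kappa$ many elements act in the same way, and they generate $S$. So $S$ acts through a cyclic semigroup equal to its own square, that is, through a finite group. It follows that $y\in yxS$ for all $x,y\in S$. Thus $y\in zS^1$ implies $z\in yS^1$. By \eqref{e:div}, $yS^1$ is not small, a contradiction.
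\end{proof}

\begin{claim}\label{c:unb} The cardinals $|zS^1|$ have no bound below $\kappa$, and neither do the cardinals $|S^1z|$.
\end{claim}

\begin{proof} Suppose that all $|zS^1|$ are less than a regular $\nu$ with $\cf(\kappa)<\nu<\kappa$. Take distinct $y_\alpha\in S$ for $\alpha<\nu$. The small sets $\{z:\forall\beta\ge\alpha\;(y_\beta\notin zS^1)\}$ form an increasing $\nu$-sequence with union $S$, which is impossible. The other statement is symmetric.
\end{proof}

\begin{claim}\label{c:cf} $\cf(\kappa)=\w$.
\end{claim}

\begin{proof} For $\mu<\kappa$ the set $I_\mu=\{z:\min(|zS^1|,|S^1z|)\le\mu\}$ is a union of two proper ideals, and so is small. Choose $yy'\notin I_\mu$. The small one-sided ideals $\{z:y\notin S^1z\}$ and $\{z:y'\notin zS^1\}$ lie in some $I_{\mu'}$. If $z,z'\notin I_{\mu'}$, then $yy'\in S^1zz'S^1$ and so $zz'\notin I_\mu$. Start with a nonempty $I_{\mu_0}$ and put $\mu_{n+1}=\mu_n'$. The complement of $\bigcup_nI_{\mu_n}$ is closed under products, and it is not small if $\cf(\kappa)>\w$.
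\end{proof}

\begin{claim}\label{c:pcf} If $\mu=|zS^1|$ is uncountable, then $\mu$ is singular and $\cf([\mu]^\w)\ge\kappa$.
\end{claim}

\begin{proof} Suppose not, and let $\Omega=zS^1$. If $\mu$ is regular, let $\mathcal C$ be the family of proper initial segments of $\Omega$ in a well-order of type $\mu$. Otherwise let $\mathcal C$ be a stationary subset of $[\Omega]^\w$ of size $\cf([\mu]^\w)$. Such a set exists by a theorem of Shelah; see \cite{Shioya}. In both cases $\mathcal C$ is small, and we may assume that its members contain $z$.

For $A\in\mathcal C$ the set $S_A=\{x:Ax\subseteq A\}$ is closed under products and differs from $S$, so it is small. By Claim~\ref{c:cf} there is $\nu<\kappa$ such that $|S_A|\le\nu$ for stationarily many $A\in\mathcal C$. Each $x\in S$ preserves club many sets, so it lies in one of these $S_A$. Hence $\kappa\le\nu\cdot|\mathcal C|$, a contradiction.
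\end{proof}

If no inner model has a measurable cardinal, then the Dodd--Jensen covering theorem \cite{DJ} gives $\cf([\mu]^\w)\le\mu^+$ for all $\mu$. So Theorem~\ref{t:zfc} follows from the four claims.

\section{A combinatorial principle}\label{s:force}

The principle $(\star)$ asserts that there exist, for $n,k,i\in\w$,
\begin{itemize}
\item regular cardinals $\lambda_n$ and infinite semigroups $D_n\subseteq D_{n+1}\subseteq E_n$ with $|D_n|<\lambda_n\le|D_{n+1}|$,
\item idempotents $\mathsf e,\mathsf a_i,\mathsf b,\mathsf d\in E_n$, depending on $n$,
\item maps $t_{n,k}:E_n\to D_n$,
\end{itemize}
with the following properties.
\begin{enumerate}
\item[$(\star1)$] Let $A$ be a finite set and $n\le N<\w$. For almost all $k$, the map $t_{n,k}$ fixes $A\cap D_n$ pointwise, and $t_{n,k}(xy)=t_{n,k}(x)t_{n,k}(y)$ whenever $x,y\in E_n$ are obtained from elements of $A$ by applying at most $N$ maps $t_{l,j}$ with $l\le N$ and $j<k$.
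\item[$(\star2)$] If $Y\subseteq D_{n+1}$, $|Y|\ge\lambda_n$ and $\xi_0,\dots,\xi_r\in D_n$, then there are $g,h\in Y$ such that $\mathsf e\mathsf a_ig\mathsf bh\mathsf d\mathsf e=\xi_i$ for all $i\le r$.
\item[$(\star3)$] If $m<n$, $Y\subseteq D_{n+1}$ and $|Y|\ge\lambda_m$, then $Y$ has a subset of size $\lambda_m$ on which $t_{n,k}$ is injective for almost all $k$.
\end{enumerate}

\begin{theorem}\label{t:force} If there are infinitely many supercompact cardinals, then $(\star)$ holds in a forcing extension.
\end{theorem}

\begin{proof} By \cite{Laver} and \cite{Apter} we may assume that there are $\mu_0<\mu_1<\cdots$ such that each $\mu_n$ remains supercompact after any $\mu_n$-directed closed forcing. Put $\lambda_n=\mu_n^+$.

Using chains of length $\mu_n$, construct semigroups $D_0\subseteq D_1\subseteq\cdots$ with $|D_n|=\mu_n$ and the following closure property. Every system of fewer than $\mu_n$ equations and inequations over $D_n$ which is solvable in some extension of $D_n$ is solvable in $D_n$.

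Let $Q_n$ consist of the partial functions $\w\times D_{n+1}\times D_{n+1}\to D_n$ of size less than $\mu_n$. Force with the full product of the $Q_n$, obtaining total functions $c_n$, and put $V_n=V[(c_l)_{l\ge n}]$. In $V_n$ the cardinal $\mu_n$ is supercompact, $2^{\mu_n}\ge\mu_{n+1}$, and $D_n$ keeps its closure property. The model $V_0$ is a $\lambda_n$-c.c. extension of $V_{n+1}$.

\smallskip
\noindent{\em The semigroups $E_n$.} Work in $V_n$. Adjoin an identity $\mathsf e$ to $D_{n+1}$, obtaining a monoid $D$. Let $E_n$ be the semigroup generated by $D$ and new idempotents $\mathsf a_i,\mathsf b,\mathsf d$, subject to
$$g_0\mathsf a_ig\mathsf bh\mathsf dg_1=g_0\,c_n(i,g,h)\,g_1\qquad(g_0,g_1\in D,\;\;g,h\in D_{n+1}).$$
These relations, the idempotent laws and the multiplication table of $D$ form a length-reducing rewriting system. It is confluent, because a displayed left side can overlap another left side only in $g_0$ or $g_1$. So $D_{n+1}$ embeds in $E_n$.

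Condition $(\star2)$ holds in $V_0$. Indeed, work in $V_{n+1}$, and below a given condition of $\prod_{l\le n}Q_l$ choose conditions $q_\alpha$ and distinct elements $g_\alpha$, for $\alpha<\lambda_n$, such that $q_\alpha$ forces $g_\alpha\in\dot Y$. The $\Delta$-system lemma gives compatible $q_\alpha,q_\beta$ whose $Q_n$-coordinates do not mention $g_\beta$ and $g_\alpha$, respectively. We can then prescribe the values $c_n(i,g_\alpha,g_\beta)$.

\smallskip
\noindent{\em The ultrafilters.} Work in $V_n$ again. By the Engelking--Kar\l owicz theorem \cite{EK}, there are maps $f_{n,\gamma}:E_n\to D_n$, $\gamma<\mu_n$, such that every partial map of size less than $\mu_n$ extends to one of them. For $A\subseteq E_n$ with $|A|<\mu_n$, let $B_A$ be the set of $\gamma$ such that $f_{n,\gamma}$ is injective on $A$, fixes $A\cap D_n$, and preserves products of two elements of $A$. By the closure property $B_A\ne\emptyset$, so these sets generate a $\mu_n$-complete filter. Extend it to a $\mu_n$-complete ultrafilter $U_n^n\in V_n$ on $\mu_n$.

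For $l=n-1,\dots,0$, extend $U_n^{l+1}$ to a $\mu_l$-complete ultrafilter $U_n^l$ of $V_l$. This is possible because $Q_l$ is $\mu_l$-closed and $\mu_l$ is supercompact in $V_l$. We always choose the object with the least name in a fixed well-order from $V$. Then the sequence $(U_n^l)_{n\ge l}$ belongs to $V_l$.

\smallskip
\noindent{\em The Prikry forcing.} List the pairs $(n,k)$ with $n\le k$ in order type $\w$, by increasing $k$, and call them {\em steps}. Consider finite sequences whose entry at step $(n,k)$ lies in $\mu_n$. A condition is a tree in $V_0$ of such sequences, with a stem, in which above the stem every set of successors at a step $(n,k)$ belongs to $U_n^0$. Conditions with the same stem are compatible. Force over $V_0$, and put $t_{n,k}=f_{n,\gamma}$, where $\gamma$ is the entry of the generic branch at step $(n,k)$. For $k<n$ put $t_{n,k}=f_{n,0}$.

We claim that each $\lambda_l$ remains a regular cardinal. It suffices to bound every $\dot f:\mu_l\to\lambda_l$. Let $g(\alpha,s)$ be the value of $\dot f(\alpha)$ decided by some condition with stem $s$, or $0$ if there is none. By the chain condition, $g\le g'$ for a function $g'\in V_{l+1}$ with values in $\lambda_l$.

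Fix a stem $s_0$, an ordinal $\alpha<\mu_l$ and a length $r\ge|s_0|$. In $V_{l+1}$, backward induction gives a tree with stem $s_0$ on whose $r$-th level $g'(\alpha,\cdot)$ is bounded. At a step with $n\le l$ we keep all successors and take a supremum. At a step with $n>l$ we make the bound constant on a set in $U_n^{l+1}$. These ultrafilters are $\mu_{l+1}$-complete in $V_{l+1}$, so the intersection of the trees over all $\alpha$ and $r$ is a condition with stem $s_0$. It forces that $\dot f$ is bounded. As $s_0$ was arbitrary, the claim follows.

Condition $(\star1)$ holds by density: a node at step $(n,k)$ determines the finite set $A'$ of relevant elements, and we can shrink its set of successors into $B_{A'}$.

For $(\star2)$, let a condition $p$ force $|\dot Y|\ge\lambda_n$. Let $Y_s\in V_0$ consist of the elements forced into $\dot Y$ by extensions of $p$ with stem $s$. The set $Y$ is covered by the countably many $Y_s$ along the generic branch, so some $Y_s$ has size at least $\lambda_n$. Apply $(\star2)$ to it in $V_0$, and take a common extension of the two conditions involved.

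For $(\star3)$, take an injection $\dot f:\lambda_m\to\dot Y$ and define $g$ as above. For some initial segment $s$ of the generic branch, $f(\alpha)=g(\alpha,s)$ for $\lambda_m$ many $\alpha$. By the $\lambda_{n-1}$-c.c., the decided values of $g(\cdot,s)$ are covered by a set $A\in V_n$ of size less than $\mu_n$. By density, almost all $t_{n,k}$ are injective on $A$.
\end{proof}

\section{The monoids of labels}\label{s:labels}

The maps $t_{n,k}$ preserve products only asymptotically. In this section we replace them by homomorphisms.

\begin{lemma}\label{l:labels} Assume $(\star)$ and let $\kappa=\sup_n\lambda_n$. There are monoids $G_n$ with $|G_n|=|D_n|$ and monoid homomorphisms $\varphi_{n,k,i}:G_{n+1}\to G_n$, for $n,k\in\w$ and $1\le i\le7$, with the following properties.
\begin{enumerate}
\item If $Y\subseteq G_{n+1}$ and $|Y|\ge\lambda_{m+1}$, then $|\varphi_{n,k,i}[Y]|\ge\lambda_m$ for all $i$ and almost all $k$.
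\item Suppose that $1\in Y_n\subseteq G_n$, that $\sup_n|Y_n|=\kappa$, and that $\varphi_{n,k,1}[Y_{n+1}]\cdots\varphi_{n,k,7}[Y_{n+1}]\subseteq Y_n$ for all $n,k$. Then $Y_n=G_n$ for all $n$.
\end{enumerate}
\end{lemma}

\begin{proof} Put $t_{n,k}(1)=1$. The {\em level} of a node $s$ of the tree $\w^{\le n}$ is $n-|s|$. Let $G_n$ be the set of functions $f$ on this tree with $f(s)\in D_{n-|s|}^1$ such that, for all but finitely many {\em exceptional} nodes $s\cc k$,
$$f(s\cc k)=\begin{cases}t_{n-|s|-1,k}(f(s))&\mbox{if $s$ is empty or its last entry is less than $k$},\\ 1&\mbox{otherwise.}\end{cases}$$
Such a function is determined by its exceptional nodes and its values at them and at the root. So $|G_n|=|D_n|$.

The set $G_n$ is closed under pointwise multiplication. Indeed, let $f,f'\in G_n$, and apply $(\star1)$ to the finitely many determining values. For almost all $k$, no node $s\cc k$ is exceptional for $ff'$. For each of the other $k$, only finitely many $s$ with last entry less than $k$ have $f(s)\ne1$.

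The formula $(\pi_sf)(s')=f(s\cc s')$ defines homomorphisms $\pi_s:G_n\to G_{n-|s|}$. We call $\pi_sf$ the {\em subtree} of $f$ at $s$. Replacing a subtree by any other element of $G_{n-|s|}$ gives an element of $G_n$. We identify $f\in G_n$ with the element of $G_{n+1}$ which has the subtree $f$ at the node $0$ and equals $1$ elsewhere. Then $\pi_0$ is a retraction.

Since there are only countably many possible sets of exceptional nodes, we have the following facts for $Y\subseteq G_n$. The second uses $(\star3)$.
\begin{enumerate}
\item[(a)] If $|Y|\ge\lambda_m$, then $Y$ takes at least $\lambda_m$ values at some node, which has level greater than $m$.
\item[(b)] If $Y$ takes at least $\lambda_m$ values at a node $s$ of level greater than $m+1$, then it does so at $s\cc k$ for almost all $k$.
\end{enumerate}

Every idempotent $u\in D_m$ is the root value of an idempotent $\hat u\in G_m$. To see this, take any $f$ with $f(\emptyset)=u$, and replace by $1$ the finitely many subtrees $\pi_kf$ that differ from $\pi_kf^2$. Let $\chi_u:G_{m+1}\to G_m$ be the homomorphism which sends $f$ to $\hat u$ if $f(\emptyset)\ne1$, and to $1$ otherwise.

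Let $\Psi$ be the smallest family of homomorphisms between the $G_n$ such that:
\begin{itemize}
\item it contains the identity maps, the trivial maps, the $\pi_s$, and the $\chi_u$ for all idempotents $u$ of the form $t_{m,k}(\mathsf x)$ with $\mathsf x\in\{\mathsf e,\mathsf b,\mathsf d,\mathsf a_0,\mathsf a_1,\dots\}$;
\item it is closed under composition;
\item together with $\varphi:G_n\to G_{l+1}$ and $\psi:G_n\to G_l$ it contains, for every $k$, the map sending $f$ to $\varphi(f)$ with its subtree at $k$ replaced by $\psi(f)$.
\end{itemize}
This family is countable. For $n\ge1$, enumerate the $7$-tuples of its members $G_{n+1}\to G_{n-1}$ as $(\psi_{n,k,i})_{i\le7}$, $k\ge1$.

If $n=0$ or $k=0$, put $\varphi_{n,k,i}=\pi_k$. Otherwise obtain $\varphi_{n,k,i}(f)$ from $\pi_kf$ as follows. Replace the subtree at $0$ by $\psi_{n,k,i}(f)$, and the subtrees at $1,2,\dots$ by the finitely many elements $\pi_{s\cc k}f\in G_{n-1}$ with $\emptyset\ne s\in k^{\le n}$.

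For every $s$ with $|s|\le n$ and almost all $k$, the value $f(s\cc k)$ can be recovered from $\varphi_{n,k,i}(f)$. So (1) follows from (a) and (b).

To prove (2), fix $f\in G_l$. Choose $m\ge2l+3$ and $n$ with $|Y_n|\ge\lambda_m$. By (a) and (b), $n>m$ and $Y_n$ takes at least $\lambda_m$ values at a node $s$ of level $m+1$. By the hypothesis, $\psi_1[Y_n]\cdots\psi_7[Y_n]\subseteq Y_{n-2}$ for all $\psi_1,\dots,\psi_7:G_n\to G_l$ in $\Psi$.

\begin{claim} Let $s_0,\dots,s_r\in\w^{\le l}$ be distinct nodes of equal length. Then there is $z\in Y_{n-2}\cap G_l$ which agrees with $f$ at each $s_i$ and on almost all of the subtrees at the nodes $s_i\cc k$, and which equals $1$ elsewhere.
\end{claim}

\begin{proof} We may discard the nodes with $f(s_i)=1$. By $(\star2)$ there are $g,h\in Y_n$ with $\mathsf e\mathsf a_ig(s)\mathsf bh(s)\mathsf d\mathsf e=f(s_i)$ in $E_m$ for all $i$. Apply $t_{m,k}$ for a large $k$. By $(\star1)$, $f(s_i)$ is the root value of a product of seven elements of $G_m$. These are the images of $g,g,g,g,h,g,g$ under maps of the form $\chi_u\pi_s$ or $\pi_{s\cc k}$. Composing with maps $\pi_{k'}$ for successively chosen large $k'$, we move this product to $G_{l-|s_i|}$ without changing its root value.

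For each of the seven factors, combine the maps obtained for the various $i$ by placing the $i$-th image at the node $s_i$. The product now agrees with $f$ at every $s_i$, and hence on almost all subtrees at the nodes $s_i\cc k$. Finally, compose with the homomorphism which replaces the remaining subtrees by $1$.
\end{proof}

Apply the claim to the root, then to the roots of the omitted subtrees, and so on. This writes $f$ as a product of $l+1$ elements of $Y_{n-2}\cap G_l$ with disjoint supports. Since $\pi_0[Y_{j+1}Y_{j+1}]\subseteq Y_j$ for all $j$ and $n-2\ge2l$, we get $f\in Y_l$.
\end{proof}

\section{Small cancellation and positive words}\label{s:step}

This section and the next one are in ZFC. A {\em directed group} is a torsion-free group $H$, with the word length $|\cdot|$ of a finite generating set, together with a family of {\em letters} whose values in $H$ have length at most $1$. Words and paths formed from letters, without inverses, are called {\em positive}, and so are the values of nonempty positive words. We require the following.
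\begin{enumerate}
\item[(H1)] The identity is not positive, and the metric on $H$ satisfies the four-point inequality of trees up to the additive error $3$.
\item[(H2)] If $D\ge1$ and $g,h\in H$ both move each of two points at distance at least $50D$ by at most $D$, then $gh=hg$.
\item[(H3)] $|gch|\ge|g|+|h|-|c|-3$ for all positive $g,h$ and all $c\in H$.
\end{enumerate}
By (H3), a positive path follows a geodesic at distance $O(1)$ and backtracks by $O(1)$ only. Also, two positive paths can run $O(1)$-close in opposite directions for a length $O(1)$ only.

Here $O(\cdot)$ hides absolute constants. We fix integers $\rho,b,K,M$ in this order, each sufficiently large in terms of the preceding ones, and put
$$\theta=10^5b,\qquad L=1000Kb,\qquad\eta=L/10^4.$$
Thus $1\ll\rho\ll b<\theta\ll\eta<L\ll M$. {\em None of these numbers depends on $H$.} A quantity is {\em bounded} if it has a bound depending only on $\rho,b,K$. The letter $C$ denotes such bounds.

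\subsection*{Admissible words} Fix an infinite family of integer sequences $0=k_0<k_1<\dots<k_K$, called {\em codes}, such that the ratio $(k_{i+2}-k_i)/(k_{i+1}-k_i)$ determines both the code and the index $i\in\{1,\dots,K-2\}$. Suppose that a pair $(\sigma,\sigma')$ of nonempty positive words is attached to some of the codes. For such a code and a nonempty positive word $j$, assume that
\begin{equation}\label{e:adm}
|\sigma|,|\sigma'|,|j^{k_K}|\le1,\quad\mbox{and $\sigma$ commutes with none of $j,\sigma'j^{k_0},\dots,\sigma'j^{k_K}$.}
\end{equation}
Let $a$ be least with $|\sigma^a|=b$, and put
$$g_i=\sigma^a\sigma'j^{k_i},\qquad W=g_1^{1000}g_2^{1000}\cdots g_K^{1000}.$$
Such words $W$ are called {\em admissible}, and their subwords $\sigma^a$ are called {\em runs}. By (H3), $|g_i|=b+O(1)$ and $0.99L\le|W|\le1.01L$. Only finitely many codes and values of $j$ satisfy \eqref{e:adm}.

A {\em copy} is a path labelled by an admissible word. We identify copies with the same code, the same value of $j$ and the same initial vertex.

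\begin{lemma}\label{l:pieces}
\begin{enumerate}
\item If $h$ is positive and $|h|\le1$, then a path labelled by a power of $h$ overlaps any copy by at most $\theta/10$.
\item Distinct copies overlap by at most $\theta/10$.
\item A positive path with $N$ letters overlaps at most $N$ copies by $\eta$ or more.
\end{enumerate}
\end{lemma}

\begin{proof} Consider a path labelled $g_i^2$, starting at $1$. We claim that no $f\ne1$ moves by $O(1)$ all its points within distance $b/4$ of the vertex $g_i$. The element $\sigma$ moves the first run by $O(1)$, and $g_i\sigma g_i^{-1}$ moves the second run by $O(1)$. By (H2), $f$ would commute with both. By malnormality of centralizers, $g_i$ would commute with $\sigma$, contrary to \eqref{e:adm}. The claim implies (1).

It also implies that $g_i$ is not a proper power, for $0\le i\le K$. Otherwise some power $f$ of a root of $g_i$ shifts the line labelled $g_i^\infty$ by an amount between $b/3-O(1)$ and $b/2+O(1)$. Then $f\sigma f^{-1}$ contradicts the claim.

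To prove (2), suppose that two copies overlap by more than $\theta/10$. Use bars for the data of the second one. The copies run in the same direction. There are $i,i'$ such that, for $t=0,1,2$, the blocks $g_{i+t}^{1000}$ and $\bar g_{i'+t}^{1000}$ overlap by at least $400b$. Let $x_t,\bar x_t$ be the initial vertices of these blocks. By (H2), the elements $x_tg_{i+t}x_t^{-1}$ and $\bar x_t\bar g_{i'+t}\bar x_t^{-1}$ commute. They are not proper powers and they translate in the same direction, so they are equal.

It follows that $c=x_t^{-1}\bar x_t$ does not depend on $t$, and $g_{i+t}=c\bar g_{i'+t}c^{-1}$. Hence
$$j^{\,k_{i+t}-k_i}=c\,\bar j^{\,\bar k_{i'+t}-\bar k_{i'}}c^{-1}\qquad(t=1,2).$$
Comparing the ratios of the exponents, we see that the codes coincide and $i=i'$. So $j=c\bar jc^{-1}$, and $c$ commutes with $g_0$. Therefore $c=g_0^u$, where by symmetry we may assume $u\ge0$. The element $j$ moves $1$ and $c$ by $O(1)$. If $u>0$, it therefore moves the run from $1$ to $\sigma^a$ by $O(1)$, and so commutes with $\sigma$. This contradicts \eqref{e:adm}. So $c=1$ and the copies coincide.

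By (2), long overlaps with two distinct copies cannot begin at the same vertex of a positive path. This gives (3).
\end{proof}

\subsection*{The quotient} Let $F=H*\langle y\rangle$, and let $X$ be its Cayley graph, with $y$ as an additional generator. Add to the old letters some {\em new letters}, including $y$, with values of the form $\alpha y\beta$, where $\alpha,\beta\in H$ and $|\alpha|,|\beta|\le\rho$. Suppose that some admissible words $W$ are assigned a new letter $t$, the {\em target} of $W$, which depends only on the code.

Let $R$ consist of the conjugates of the elements $(Wt^{-1})^{\pm1}$. They have $y$-exponent $\mp1$, so they are not proper powers. By Lemma~\ref{l:pieces}, distinct axes overlap by at most $\theta$. Let $\bar F=F/\langle R\rangle$, with Cayley graph $\bar X$. By Lemma~\ref{l:SC}, $\bar F$ is torsion-free, and we have:
\begin{itemize}
\item[(G)] every path in $X$ which closes up in $\bar X$ but not in $X$ advances by at least $\|r\|-\eta$ along the axis of some $r\in R$.
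\end{itemize}
From now on ``axis'' refers to elements of $R$. The image of an axis in $\bar X$ is a loop, called a {\em cell}. It has exactly one $y$-edge, its {\em core}. The {\em forward} direction on a cell is that of $W$.

A geodesic in $X$ is {\em reduced} if it overlaps the axis of each $r\in R$ by at most $\|r\|-10\eta$. Lifts of geodesics of $\bar X$ are reduced.

\begin{lemma}\label{l:reduced} Let $p$ be a reduced geodesic.
\begin{enumerate}
\item If a path overlaps every axis by at most $5\eta$ and has the same value as $p$ in $\bar F$, then it has the same value in $F$.
\item The length of $p$ is at most $C$ times the distance between its ends in $\bar X$.
\item The graph $\bar X$ is $C$-hyperbolic.
\end{enumerate}
\end{lemma}

\begin{proof} Statement (1) is immediate from (G).

For (2), let $c$ be the lift of a geodesic of $\bar X$ with the same ends as $p$. We show $|p|\le(2L/\eta)|c|$ by induction on $|c|$. This is clear if $pc^{-1}$ closes up in $X$. Otherwise cancel the parts of $p$ and $c^{-1}$ that run together at their junction, of length $u$, say. The arc given by (G) passes from $p$ to $c^{-1}$, and at least $8\eta$ of it lies along $c^{-1}$. Replace this arc by the rest of the cell. Then $p$ becomes shorter by at most $u+2L$, and $c$ by at least $u+\eta$.

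For (3), take a loop in $\bar X$. If its lift is not a $10L$-local geodesic, a relation of length at most $20L$ shortens it. Otherwise the lift is $O(1)$-close to a geodesic, and by (G) a relation of length $O(L)$ shortens it. So $\bar F$ has a Dehn presentation with relators of length $O(L)$. Hence it is hyperbolic, with a constant depending only on $L$.
\end{proof}

In the next lemma the bounds may also depend on $D$.

\begin{lemma}\label{l:ladder} Let $p,q$ be reduced geodesics whose corresponding ends are at distance at most $D$ in $\bar X$. The resulting quadrilateral in $\bar X$ can be cut, by paths joining $p$ to $q$, into a row of quadrilaterals. Boundedly many of them are {\em exceptional} and have bounded perimeter. Each of the others has joining paths of length at most $3\eta$, and is either
\begin{itemize}
\item {\em flat}: it closes up in $X$; or
\item a {\em rung}: it goes once around a cell, its sides on $p$ and $q$ overlap this cell by at least $5\eta$ each, and one of them by at least $L/4$.
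\end{itemize}
No two flat quadrilaterals are adjacent.
\end{lemma}

\begin{proof} We cut pieces off the two ends. First tighten each end as follows. Lift $pcq^{-1}$, where $c$ is the joining path at that end. If the lifts of $p$ and $q$ come $O(1)$-close, replace $c$ by a path of length $O(1)$ at the farthest such place. Otherwise replace $c$ by a shortest path between the lifts. The piece cut off closes up in $X$, and the new path $pcq^{-1}$ is $O(1)$-close to a geodesic.

Stop if the remaining quadrilateral closes up in $X$. Stop also if $p$ or $q$ has length at most $2L$; then the remainder is bounded, by Lemma~\ref{l:reduced}(2). Otherwise (G) gives an arc of length $\|r\|-\eta$ along $pcq^{-1}$ at one of the ends. Replace it by the rest of the cell, obtaining a new joining path, and repeat.

Suppose that $|c|\le3\eta$. As $p$ and $q$ are reduced, the arc runs along each of them for at least $5\eta$. So we cut off a rung, and the new joining path has length at most $2\eta$. Suppose that $|c|>3\eta$. Then the arc contains either all of $c$, or at least $8\eta$ of it, and the joining path becomes shorter by at least $\eta$. So this case occurs boundedly often. Finally, cut bounded ends off the flat pieces that have a long joining path, and unite adjacent flat pieces.
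\end{proof}

\subsection*{Reduction of positive paths} Let $q$ be a positive path in old and new letters. Whenever a subpath in old letters overlaps all but at most $20\eta$ of a copy that has a target, choose a subpath running along this copy and omitting at most $21\eta$ at each end. By Lemma~\ref{l:pieces}(2), the chosen subpaths can be made disjoint. Now {\em flip} each of them: replace it by the path which goes around the other side of the cell, through the target.

In the resulting path all $y$-edges are traversed positively. Each {\em gap}, that is, each part before, between or after these edges, consists of a positive path in old letters and two {\em tails} of length at most $22\eta$. Up to $O(\rho)$, a tail is the inverse of a positive path. A geodesic $p$ in $X$ joining the ends of the resulting path is called the {\em reduction} of $q$. It passes through all these $y$-edges. So each $y$-edge of $p$ comes from a new letter of $q$ or from a flip.

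\begin{lemma}\label{l:pos} Let $p$ be the reduction of $q$, and let $d$ be the distance between their ends in $\bar X$.
\begin{enumerate}
\item The geodesic $p$ is reduced, and runs backward along any cell for at most $100\eta$.
\item The number of new letters in $q$ and the length of its value in $F$ are at most $C(d+1)$.
\item In $\bar X$, the path $q$ follows a geodesic at bounded distance with bounded backtracking.
\item If $a\ge M$ and the ends of $q$ are within $a/20$ of the ends of a path $y^a$ in $\bar X$, then the image of $p$ contains the middle half of this path as a subpath.
\end{enumerate}
\end{lemma}

\begin{proof} A forward overlap of $p$ with an axis contains no $y$-edge, so it lies in one gap. By (H3), the tails contribute at most $O(\rho)$ to it, and the positive part was not flipped. So the overlap is at most $\|r\|-19\eta$. In the backward direction each gap contributes at most $44\eta+O(\rho)$, so at most two gaps are involved. This proves (1).

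The length of the value of $q$ in $F$ exceeds $|p|$ by at most $O(L)$ for each $y$-edge of $p$. So (2) follows from Lemma~\ref{l:reduced}(2). In $X$ the path $q$ follows a geodesic up to $O(\rho)$. By (2), applied to the subpaths of $q$, this geodesic maps to a quasi-geodesic of $\bar X$. This gives (3).

For (4), note that $y^a$ is a geodesic of $\bar X$, by Lemma~\ref{l:reduced}(1). Its second and ninth tenths are $C$-close to subpaths of $p$. Apply Lemma~\ref{l:ladder} to each of them. There are no rungs, so there are long flat pieces. Hence $p$ shares an edge with each of these two tenths. The part of $p$ between these edges is labelled by a power of $y$, by Lemma~\ref{l:reduced}(1).
\end{proof}

\begin{lemma}\label{l:step} The group $\bar F$, with the old and new letters, and with the ball of radius $M$ in $\bar X$ as its generating set, is a directed group.
\end{lemma}

\begin{proof} The new distance is $\lceil d/M\rceil$, where $d$ is the distance in $\bar X$. So the letters have length at most $1$, and the four-point condition follows from Lemma~\ref{l:reduced}(3). If a positive word is trivial in $\bar F$, then its reduction is trivial. So it has no new letters and no flips, and it is trivial in $H$. This proves (H1). In the rest of the proof, distances are taken in $\bar X$.

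\smallskip
For (H3), it suffices to prove the inequality in $\bar X$ with $C$ in place of $3$. By hyperbolicity and Lemma~\ref{l:pos}(3), we need to bound the length of two positive paths which run $C$-close in opposite directions. Let $p_1,p_2$ be their reductions, and apply Lemma~\ref{l:ladder} to $p_1$ and $p_2^{-1}$.

By Lemma~\ref{l:pos}(1), every rung goes around its cell in the forward direction, so its boundary has $y$-exponent $-1$. Flat pieces have exponent $0$. The exponent of the whole boundary is, up to a bounded error, the number of $y$-edges in $p_1$ and $p_2$. Hence there are only boundedly many rungs and $y$-edges. If $p_1$ were long, a long part of a flat piece would lie in one coset of $H$. This contradicts (H3) in $H$.

\smallskip
For (H2), we first show that for every bounded $D_0$ there is a bounded $A$ with the following property: if $g,h$ move all points of a geodesic $p$ of length $A$ by at most $D_0$, then they commute. Choose $A_1$ and $N$ large in terms of $D_0$ and $L$, and then $A$ much larger.

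Suppose that a subsegment $p'$ of length $A_1$ overlaps every cell by less than $L/5$. Apply Lemma~\ref{l:ladder} to $p',gp'$ and to $p',hp'$. There are no rungs. So $g$ and $h$ have lifts in $F$ which move a long common subsegment of the lift of $p'$ by an amount independent of $A_1$. If a long part of this subsegment has no $y$-edges, then the lifts preserve the coset of $H$ containing that part, and they commute by (H2) in $H$. Otherwise they act as shifts on a long sequence of $y$-edges. Then their commutator fixes a $y$-edge, and so is trivial.

Now suppose that every subsegment of length $A_1$ overlaps some cell by at least $L/5$. Call such cells {\em markers}. If $g$ and $h$ do not commute, then the $N^2$ elements $f=g^ih^j$, $0\le i,j<N$, are distinct. Apply Lemma~\ref{l:ladder} to $fp$ and $p$. Let $c$ be a marker such that the overlap of $fc$ with $fp$ avoids the exceptional pieces. Either $fc$ is the cell of a rung, or all but $O(\theta)$ of this overlap lies in a single flat piece. In both cases $fc$ overlaps $p$ by at least $\eta$. As $A$ is large, one marker $c$ works for all $f$. The $N^2$ cells $fc$ have distinct cores, and they meet $p$ in a subsegment of length $O(ND_0+L)$. But distinct overlaps begin at distinct vertices. This is a contradiction.

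Finally, let $g,h$ move the ends of a geodesic of length at least $20D+2A$ by at most $D$. On its middle part they act as shifts, up to a bounded error. So $k=[g,h]$ and $gkg^{-1}$ move a subsegment of length $A$ by a bounded amount $D_0$, which does not depend on $D$ or $A$. Hence they commute. If $k\ne1$, malnormality puts $g$, and then $h$, in the cyclic centralizer of $k$, which is absurd. So $gh=hg$. As $M\gg A$, this gives (H2) for the new metric.
\end{proof}

\section{A countable semigroup with infinitely many levels}\label{s:tower}

We shall apply Lemma~\ref{l:step} downwards from a level $s$ to level $0$, and then let $s$ tend to infinity.

The alphabet does not depend on $s$. It is the smallest set which contains, as letters of {\em level} $n$, the symbols
$$y_n,\qquad y_n[o],\qquad[o]^{-1}y_n$$
for every triple $o=(w,i,i')$, where $i,i'\in\w$ and $w$ is a word in letters of level greater than $n$. The alphabet is countable. From now on all words are positive words in it.

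For each $n$ we choose pairwise distinct codes as follows.
\begin{itemize}
\item There is a {\em general} code for every pair $(\sigma,\sigma')$ of nonempty words in letters of level greater than $n$. It may be used with any such word $j$.
\item There is a {\em pure} code for every $e\in\w$. Its pair is $(y_{n+1},y_{n+2})$, and it is used only with $j=y_{n+3+k_K}$. The corresponding word, if admissible, is denoted by $V_{n,e}$.
\end{itemize}
The words $V_{n,2k}$ are called {\em reading words}. We fix seven of the runs of a reading word, in the same blocks for all such words. They are to lie within $L/20$ of the midpoint and at least $10\eta$ apart. The middle letters $y_{n+1}$ of these runs, in their natural order, are the seven {\em slots} of the word.

Enumerate the letters of level $n$ other than $y_n$, and also the words in letters of level greater than $n$. Fix disjoint finite sets $J_i$ of odd numbers such that $|J_i|$ exceeds the total number of letters in the first $i$ words.

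\subsection*{The finite towers} Fix $s$, and disregard letters of level greater than $s$. Let $H_{s+1}$ be the trivial directed group, with no letters. Given $H_{n+1}$, we obtain $H_n$ from Lemma~\ref{l:step}, taking the letters of level $n$ as the new letters. It remains to specify their values and the targets.

Let $o=(w,i,i')$. List the copies in $H_{n+1}$ which the path $w$ overlaps by at least $\eta$. Let $v$ be the initial vertex of the $i$-th copy, and $x$ the $i'$-th vertex of $w$. Put $\beta=v^{-1}x$ if this is defined and has length at most $\rho$, and $\beta=1$ otherwise. The letters $y_n[o]$ and $[o]^{-1}y_n$ have the values $y_n\beta$ and $\beta^{-1}y_n$.

All admissible general words and reading words have the target $y_n$. The $i$-th letter other than $y_n$ is the target of $V_{n,e}$, where $e\in J_i$ is least such that $V_{n,e}$ is admissible and none of the first $i$ words overlaps a copy of it by $\eta$ or more. If there is no such $e$, this letter is not a target. By Lemma~\ref{l:pieces}(3), $e$ exists as soon as all the words $V_{n,e}$ with $e\in J_i$ are admissible.

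We have homomorphisms $H_{n+1}\to H_n$. Writing $|\cdot|_n$ for the length in $H_n$, we have $|g|_n\le\lceil|g|_{n+1}/M\rceil$.

\begin{lemma}\label{l:basic}
\begin{enumerate}
\item A nontrivial element of $H_{n+1}$ of length at most $0.9L$ remains nontrivial in $H_0$.
\item Suppose that a word has the value $y_m$ in $H_0$. Then its letters have level at least $m$, its reduction at level $m$ is the single edge $y_m$, and its subwords have length at most $1$ in $H_m$.
\item Suppose that $\sigma$ contains a letter of level $l$, that $j$ is a nonempty word in letters of level greater than $l$, and that $|j|_{l+1}\le1$. Then $\sigma$ and $j$ do not commute in any $H_n$ in which they are defined.
\item For a nonempty word $\sigma$ in letters of level at least $n$, we have $|\sigma^a|_n\to\infty$ as $a\to\infty$, uniformly in $s$.
\end{enumerate}
\end{lemma}

\begin{proof} Statement (1) follows from (G), applied at each level.

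For (2), let $n<m$ and suppose that the equality holds in $H_n$. By Lemma~\ref{l:reduced}(1), the reduction at level $n$ has no $y_n$-edges. So there are no letters of level $n$ and no flips, and the equality holds in $H_{n+1}$. At level $m$, use Lemmas~\ref{l:reduced}(1) and \ref{l:pos}(3).

For (3), commuting positive elements satisfy $\sigma^a=j^{a'}$ for some $a,a'\ge1$. By Lemma~\ref{l:pieces}(1), the argument just given applies to this equality at every level $n\le l$. At level $l$ it gives a contradiction.

For (4), apply Lemma~\ref{l:pos}(2) at the least level of a letter of $\sigma$, and then at the lower levels.
\end{proof}

In particular, each $V_{n,e}$ is admissible for all large $s$, and the exponent $a$ belonging to a given code takes only finitely many values as $s$ varies.

The next lemma is the reason for introducing the letters $y_n[o]$ and $[o]^{-1}y_n$.

\begin{lemma}\label{l:merge} Let $q$ be a positive path in $H_n$ whose ends are $O(1)$-close to the ends of a run $y_n^a$ of a pure word. Then there are positive paths from the beginning of the run to a vertex of $q$, and from a vertex of $q$ to the end of the run. Their labels can be taken from a finite set depending only on $n$ and the label of $q$, and not on $s$.
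\end{lemma}

\begin{proof} We use downward induction on $n$, and construct the first path; the second is symmetric. As $a\ge(b-1)M$, Lemma~\ref{l:pos}(4) shows that the reduction of $q$ contains the middle half of the run. Consider two consecutive edges in the middle. Observe that if a letter of level $n$ is drawn through one of them, then its initial vertex can be reached from the beginning of the run. We follow the run, and if the letter is $[o]^{-1}y_n$, we replace the preceding $y_n$ by $y_n[o]$.

If one of the two edges comes from a letter of $q$, we are therefore done.

Suppose that one of them comes from a flip with a target $t\ne y_n$. Then we can reach the beginning of the flipped copy of $V_{n,e}$. Follow this copy to a run near its midpoint, and apply the induction hypothesis in $H_{n+1}$ to the subpath of $q$ along that run. A subword of $q$ overlaps the copy by more than $\eta$, so the number of $t$ is less than the number of this subword in our enumerations. Hence only finitely many $t$ and $e$ can occur.

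Otherwise both edges come from flips with target $y_n$. Their common vertex $v$ is the end of one flipped copy and the beginning of the other. The two copies form a positive path in $H_{n+1}$. A subpath $w$ of $q$, in letters of level greater than $n$, starts near the first copy and ends near the second. By (H3), $w$ has a vertex $x$ with $|v^{-1}x|_{n+1}=O(1)\le\rho$. So $x$ can be reached using a letter $y_n[o]$ with $o=(w,i,i')$. By Lemma~\ref{l:pieces}(3), there are only finitely many possibilities for $o$.

The depth of the induction is limited by the largest level of a letter of $q$. This gives the last assertion.
\end{proof}

\begin{lemma}\label{l:follow} Let $m<l$. For $m\le i<l$, let $c_i$ be a reading word $V_{i,2k}$, and let $h_i$ be the prefix preceding one of its slots. Put $z_i=h_i\cdots h_{l-1}$. Suppose that a word $q$ has the value $y_m$ in $H_0$, and that the prefix preceding some occurrence of $y_l$ in $q$ has the value $z_m$.

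Then for $m\le i<l$ this occurrence lies in a subword $q_i$, in letters of level greater than $i$, with the following property. Draw $c_i$ in $H_{i+1}$ starting at $1$, and draw $q_i$ so that the occurrence starts at $z_i$. Then $q_i$ runs $O(1)$-close to $c_i$, omitting at most $25\eta$ at each end.
\end{lemma}

\begin{proof} Put $z_l=1$. By downward induction $|z_{i+1}|_{i+1}\le1$, so in $H_{i+1}$ the point $z_i$ is within distance $1$ of a slot of $c_i$. We now use upward induction on $i$, working in the graph $\bar X$ of level $i$.

First we find a subpath of $q$, drawn so that the occurrence starts at $z_i$, whose reduction contains a segment $I$ of the line $\langle y_i\rangle$ including the edge from $1$ to $y_i$. For $i=m$, take $q$ itself, and use Lemma~\ref{l:basic}(1,2). For $i>m$, take the part of $q_{i-1}$ along the run containing the slot, translate it by $h_{i-1}^{-1}$, and use Lemma~\ref{l:pos}(4). In this case, by Lemma~\ref{l:pos}(3), the occurrence comes between the first and the last edge of $I$.

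The gaps concerned have trivial values. So either $z_i$ is within $100\eta$ of $I$, or it lies on a flipped subpath which follows a cell $c'$ with core in $I$. Suppose that we are not in the second case with $c'$ equal to the cell of $c_i$. Form a loop as follows. Go from $z_i$ back along $c_i$ to $1$, and then along $I$. In the second case, continue along the shorter side of $c'$. Close up by a path of length at most $100\eta$.

The lift of this loop overlaps every axis by at most $0.7L$, so by (G) it is closed. But its first part advances by at least $0.4L$ along the axis of $c_i$, while the other parts together advance by at most $0.02L$, in absolute value. This is a contradiction.

So the occurrence lies on a flipped subpath $q_i$ following $c_i$. Its position relative to $c_i$ is $z_i$ in $H_i$, and hence in $H_{i+1}$, by Lemma~\ref{l:basic}(1).
\end{proof}

Note that $q_i$ extends for more than $L/4$ on both sides of the occurrence.

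\subsection*{The limit} Fix a nonprincipal ultrafilter on the set of all $s$; ``for most $s$'' refers to it. Let $\Gamma$ be the subgroup of the ultraproduct of the groups $H_0$ generated by the letters. By Lemma~\ref{l:basic}(4), a code and a word $j$ which satisfy \eqref{e:adm} for most $s$ give the same admissible word for most $s$. So admissible words, slots and targets make sense in $\Gamma$. A word and its target have the same value. Every letter other than the $y_n$ is the target of a pure word which is not a reading word.

An {\em edge of level $n$} is a pair $\e=(x,n)$ with $x\in\Gamma$. Its ends are $\e^-=x$ and $\e^+=xy_n$. Its {\em child of type $(k,i)$} is the edge $(xh,n+1)$, where $h$ is the prefix of $V_{n,2k}$ preceding the $i$-th slot. The {\em descendants} of $\e$ are $\e$ itself, its children, their children, and so on.

A positive path in $\Gamma$ is {\em inside} $\e$ if it is a subpath of a positive path from $\e^-$ to $\e^+$. An occurrence of a letter $y_l$ in a path, starting at the vertex $x$, is {\em seen from} $\e$ if $(x,l)$ is a descendant of $\e$.

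\begin{lemma}\label{l:skeleton}
\begin{enumerate}
\item No nonempty word is trivial in $\Gamma$. Every descendant of an edge is reached by a unique sequence of types.
\item Let a path $w$ from $\zeta^-$ to $\zeta^+$ be inside $\e$. If an occurrence in $w$ is seen from $\e$, then $\zeta$ is a descendant of $\e$, and the occurrence is seen from $\zeta$.
\item Let $W$ be an admissible word which has a target and is not a reading word. If a path labelled $W$ is inside $\e$, then no occurrence in it is seen from $\e$.
\item For every path $w$ there is a finite set $E$ of edges with the following property. Suppose that $w$ is inside $\e\notin E$ and that some occurrence in $w$ is seen from $\e$. Then $w$ is inside a descendant $\zeta$ of $\e$ which has a child $\zeta'\in E$ such that all occurrences in $w$ seen from $\e$ are seen from $\zeta'$.
\item Let $\mathcal W$ be a set of nonempty words which, for every $N$, contains the label of a path inside an edge of level at least $N$. Then every $y_n$ is the target of a general word which is a concatenation of words from $\mathcal W$.
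\end{enumerate}
\end{lemma}

\begin{proof} In (1)--(4), let $\e$ have level $m$, and let $q$ be a positive path from $\e^-$ to $\e^+$ containing the given path. An occurrence of $y_l$ in $q$ which is seen from $\e$ gives a chain of children $\e=\e_m,\dots,\e_l$. For most $s$, Lemma~\ref{l:follow} applies, and we use its notation.

(1) The first statement follows from (H1). Every descendant lies on some path $q$ as above, obtained by nesting reading words. Two sequences of types leading to it give two subwords $q_m$ with a common part of length at least $L/2$. By Lemma~\ref{l:pieces}(2), the two copies of reading words coincide. Hence so do the slots. Continue by induction.

(2) Let $\zeta$ have level $n$. Lemma~\ref{l:basic}(2), applied to $w$ and to $q$ with $w$ replaced by $y_n$, gives $m\le n\le l$. The reduction of $w$ is the edge $\zeta$.

Suppose that this edge comes from a letter of level $n$. The parts of $w$ on both sides of this letter have length $O(\rho)$ in $H_{n+1}$. If $l>n$, then $q_n$ would contain the letter, which is impossible. So $l=n$, and the occurrence occupies $\zeta$.

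Otherwise $l>n$, and $w$ follows a copy with core $\zeta$. This copy overlaps $q_n$ by at least $L/5$. By Lemma~\ref{l:pieces}(2) it is $c_n$, and so $\zeta=\e_n$.

(3) Let the target have level $n$. Replacing $W$ by its target, we get $m\le n$. An occurrence in $W$ has $l>n$. If it is seen from $\e$, then $W$ overlaps $q_n$ by at least $L/5$. So $W$ has the code of a reading word, a contradiction.

(4) Call an index $i$ with $m\le i<l$ {\em short} if the common part of $w$ and $q_i$ has length less than $2\eta$ in $H_{i+1}$. Then $w$ lies in $q_i$ near the slot, and all smaller indices are short as well. If $i$ is not short, then a subword of $w$ overlaps $c_i$ by at least $\eta$. By Lemma~\ref{l:pieces}(3), the edges $\e_i$ with $i$ not short, and the edge $\e_l$, therefore belong to a set $E_s$ of edges over $H_0$ which depends only on $w$ and $s$, and whose size has a bound independent of $s$. Let $E$ be the set of edges which lie in $E_s$ for most $s$. It is finite.

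The set of short indices is the same for most $s$. It is nonempty, since $\e\notin E$. Let $i$ be its largest element, and put $\zeta=\e_i$ and $\zeta'=\e_{i+1}\in E$. Apply Lemma~\ref{l:merge} to two runs of $c_i$, at distance about $L/5$ from its two ends. This gives positive paths from $\zeta^-$ to a vertex of $q_i$ before $w$, and from a vertex of $q_i$ after $w$ to $\zeta^+$. Their labels come from a finite set, so the same labels work for most $s$. Thus $w$ is inside $\zeta$.

Take another occurrence in $w$ seen from $\e$. Its level is greater than $i$. For $j=m,\dots,i$, the two occurrences are less than $3\eta$ apart in $H_{j+1}$, so their subwords $q_j$ have a long common part. By Lemma~\ref{l:pieces}(2), the two chains use the same copy $c_j$. They also use the same slot, since slots are $10\eta$ apart. So the second chain passes through $\zeta'$.

(5) By Lemma~\ref{l:basic}(2), a word inside an edge of level at least $N$ has only letters of level at least $N$, and has length at most $1$ in $H_N$ for most $s$. Choose such a word $\sigma\in\mathcal W$ with $N=n+1$, and let $l$ be the level of one of its letters. Choose $\sigma'\in\mathcal W$ with $N=l+2$, and take the general code of $(\sigma,\sigma')$. Finally choose $j\in\mathcal W$ with $N$ so large that $|j^k|_{l+2}\le1$ for all $k\le k_K$. By Lemma~\ref{l:basic}(3), condition \eqref{e:adm} holds in $H_{n+1}$ for most $s$.
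\end{proof}

\section{The main result}\label{s:main}

Theorem~\ref{t:main} follows from Theorem~\ref{t:force} and the next theorem.

\begin{theorem} Assume $(\star)$. Then there is a J\'onsson semigroup of cardinality $\kappa=\sup_n\lambda_n$ which maps homomorphically onto a countable cancellative semigroup without idempotents.
\end{theorem}

\begin{proof} Take $G_n$ and $\varphi_{n,k,i}$ from Lemma~\ref{l:labels}. A {\em labelled word} is a nonempty word in which every occurrence of a letter $y_l$ carries a label from $G_l$. We write $y_l(f)$ for $y_l$ with the label $f$. An ordinary word is regarded as a labelled word with all labels equal to $1$.

To the passage from an edge of level $n$ to its child of type $(k,i)$ we attach the homomorphism $\varphi_{n,k,i}$. By composition and Lemma~\ref{l:skeleton}(1), each descendant of level $l$ of an edge $\e$ of level $m$ gets a well-defined homomorphism $G_l\to G_m$. For a labelled path $w$, apply these homomorphisms to the labels of the occurrences seen from $\e$, and multiply the results in the order of $w$. Denote the product by $\val_\e(w)\in G_m$. This value is multiplicative under concatenation of paths and invariant under translation by $\Gamma$.

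Draw labelled words as paths starting at $1$. Write $w\sim w'$ if $w$ and $w'$ have the same value in $\Gamma$, and $\val_\e(w)=\val_\e(w')$ for every edge $\e$ that they are inside. Being inside $\e$ depends only on the ends of a path, and passes to subpaths. So $\sim$ is a congruence. Let $S$ be the semigroup of labelled words modulo $\sim$.

The semigroup $S$ maps onto the subsemigroup of $\Gamma$ generated by the letters, which does not contain $1$. The elements $y_n(f)$, $f\in G_n$, are distinct, so $|S|=\kappa$.

\begin{claim}\label{c:rel}
\begin{enumerate}
\item If a labelled path $w$ leads from $\zeta^-$ to $\zeta^+$, where $\zeta$ has level $n$, then $w\sim y_n(\val_\zeta(w))$.
\item If a word which is not a reading word has the target $t$, then all its labellings are equivalent to $t$.
\end{enumerate}
\end{claim}

\begin{proof} Let $w$ be as in (1), and suppose that it is inside $\e$. If $\zeta$ is a descendant of $\e$, then by Lemma~\ref{l:skeleton}(2) the same occurrences are seen from $\e$ and from $\zeta$. So for both words $\val_\e$ is the image of $\val_\zeta(w)$ under the homomorphism attached to $\zeta$. Otherwise both values are $1$. Statement (2) follows from Lemma~\ref{l:skeleton}(3).
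\end{proof}

\begin{claim}\label{c:fin} For every word $w$ there is a finite set of edges such that the class of a labelling of $w$ is determined by its values at these edges. Each of these edges $\xi$ has one of the following properties.
\begin{enumerate}
\item[(a)] The path $w$ is inside $\xi$.
\item[(b)] For infinitely many types $(k,i)$, the edge $\xi$ is the child of type $(k,i)$ of an edge $\zeta$, of level $n$ say, such that $w$ is inside $\zeta$ and $\val_\zeta=\varphi_{n,k,i}\circ\val_\xi$ on the labellings of $w$.
\end{enumerate}
\end{claim}

\begin{proof} Take $E$ from Lemma~\ref{l:skeleton}(4). If $w$ is inside $\e\notin E$, then either $\val_\e$ is constantly $1$, or we get a pair $(\zeta,\zeta')$. In the latter case $\val_\e$ is determined by $\val_\zeta$, and $\val_\zeta=\varphi_{n,k,i}\circ\val_{\zeta'}$, where $(k,i)$ is the type of $\zeta'$.

Take the edges of $E$ that $w$ is inside. Add the edges $\zeta'$ which occur in infinitely many of the pairs, and the edges $\zeta$ from the finitely many remaining pairs.
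\end{proof}

Now let $T$ be a subsemigroup of $S$ of size $\kappa$. We must show that $T=S$.

\begin{claim}\label{c:plain} The semigroup $T$ contains all ordinary words.
\end{claim}

\begin{proof} By Claim~\ref{c:fin}, at most $|G_N|<\kappa$ elements of $S$ are inside no edge of level at least $N$. So the underlying words of representatives of elements of $T$ satisfy the hypothesis of Lemma~\ref{l:skeleton}(5). By Claim~\ref{c:rel}(2), $T$ contains every $y_n$. Every other letter is the target of a pure word which is not a reading word, and pure words are products of the letters $y_l$.
\end{proof}

Put $Y_n=\{f\in G_n:y_n(f)\in T\}$. Then $1\in Y_n$. Label the slots of $V_{n,2k}$ by elements of $Y_{n+1}$. By Claims~\ref{c:plain} and \ref{c:rel}(1), we obtain
$$\varphi_{n,k,1}[Y_{n+1}]\cdots\varphi_{n,k,7}[Y_{n+1}]\subseteq Y_n.$$

\begin{claim} $\sup_n|Y_n|=\kappa$.
\end{claim}

\begin{proof} Fix $m$. There are $\lambda_{m+1}$ elements of $T$ represented by labellings of one word $w$. They take $\lambda_{m+1}$ values at one of the edges $\xi$ of Claim~\ref{c:fin}. Hence they take at least $\lambda_m$ values at some edge $\zeta$ that $w$ is inside. In case (a) take $\zeta=\xi$, and in case (b) use Lemma~\ref{l:labels}(1).

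Extend $w$ by ordinary words to a path from $\zeta^-$ to $\zeta^+$. By Claims~\ref{c:plain} and \ref{c:rel}(1), all these values belong to $Y_n$, where $n$ is the level of $\zeta$.
\end{proof}

By Lemma~\ref{l:labels}(2), $Y_n=G_n$ for all $n$. So $T$ contains all labelled letters, and $T=S$.
\end{proof}

\section{Some remarks and open problems}\label{s:final}

Theorems~\ref{t:main} and \ref{t:zfc} leave a gap between one measurable cardinal and infinitely many supercompact cardinals.

\begin{problem} Find the consistency strength of the existence of a J\'onsson semigroup which is not a group.
\end{problem}

By Theorem~\ref{t:zfc}, every J\'onsson semigroup of cardinality less than $\aleph_{\w^2}$ is a group.

\begin{question} Is it consistent that some J\'onsson semigroup of cardinality $\aleph_{\w^2}$ is not a group?
\end{question}

Our proof uses products of unbounded length, so it does not settle the corresponding question for the semigroups studied in \cite{Banakh}.

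\begin{question} Does ZFC prove that every Shelah semigroup is a group?
\end{question}

\end{document}
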